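\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\newtheorem{problem}[question]{Problem}
\newcommand{\D}{\mathbb D}
\newcommand{\dd}{\,d}
\newcommand{\dbar}{\overline\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}

\title[Zero products on harmonic and polyanalytic Bergman spaces]{Zero products of Toeplitz operators on\\ harmonic and polyanalytic Bergman spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47B35, Secondary 30H20, 31A05, 30G20}
\keywords{Toeplitz operators, zero-product problem, harmonic Bergman space, polyanalytic functions}
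\begin{document}

\begin{abstract}
We solve the zero-product problem for Toeplitz operators on the harmonic Bergman space of the unit disk. There are two real smooth symbols with compact support whose Toeplitz operators are nonzero and annihilate each other. More generally, for each integer $p$ a single pair of such symbols has this property on all polyanalytic and polyharmonic Bergman spaces of order at most $p$. The proofs combine oscillatory symbols with harmonic phase, holomorphic differential operators, and an iteration that corrects the two symbols in turn.
\end{abstract}

\maketitle

\section{Introduction}

Let $\D$ be the unit disk and let $dA$ be Lebesgue measure on $\mathbb C$. If $\mathcal H$ is a closed subspace of $L^2(\D,dA)$ with orthogonal projection $P$, and $\varphi\in L^\infty(\D)$, the Toeplitz operator $T_\varphi$ on $\mathcal H$ is given by
$$
T_\varphi h=P(\varphi h).
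$$
The harmonic functions in $L^2(\D,dA)$ form the harmonic Bergman space $b^2(\D)$. On this space
\begin{equation}\label{eq:harmonic}
(T_\varphi h)(z)=\frac1\pi\int_\D\varphi(w)h(w)
\left\{\frac1{(1-z\overline w)^2}+\frac1{(1-\overline zw)^2}-1\right\}\dd A(w),
\end{equation}
see \cite[Chapter 8]{ABR}. For an integer $q\ge1$, the polyanalytic and polyharmonic Bergman spaces of order $q$ are
$$
A_q^2(\D)=\{h\in L^2:\dbar^{\,q}h=0\},\quad
b_q^2(\D)=\{h\in L^2:\Delta^qh=0\}.
$$
Thus $b_1^2(\D)=b^2(\D)$, and $A_1^2(\D)$ is the analytic Bergman space.

Brown and Halmos \cite{BH} showed that two nonzero Toeplitz operators on the Hardy space of the circle have nonzero product. Aleman and Vukoti\'c \cite{AV} extended this to any finite number of factors. The same problem arises on each of the spaces above.

\begin{problem}\label{prob}
Fix one of the spaces $b^2(\D)$, $A_q^2(\D)$ or $b_q^2(\D)$. If $f,g\in L^\infty(\D)$ and $T_fT_g=0$ on that space, must $f$ or $g$ vanish almost everywhere?
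\end{problem}

On analytic Bergman spaces, affirmative answers are known for special symbols. Ahern and \v Cu\v ckovi\'c \cite{AC} treated two bounded harmonic symbols on the disk. Recently Wang and Zhao \cite{WZ} treated any finite number of symbols that are harmonic in the unit ball and continuous on its closure.

On the harmonic Bergman space, Choe and Lee \cite{CL} studied commuting Toeplitz operators, Guo and Zheng \cite{GZ} studied the Toeplitz algebra, and Dong and Zhou \cite{DZ} determined when a product of two Toeplitz operators with quasihomogeneous symbols is a Toeplitz operator. On polyanalytic Bergman spaces, \v Cu\v ckovi\'c and Le \cite{CuLe} obtained results on commutators and semicommutators of finite rank for harmonic symbols. To our knowledge, Problem \ref{prob} has remained open for general bounded symbols on these spaces. Operators of finite rank cannot supply an easy counterexample. By Luecking's theorem \cite{Luecking}, a nonzero bounded symbol gives an operator of infinite rank on $A_1^2(\D)$, and hence on each space containing it. See also \cite{AR}.

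Our main result shows that the answer is negative on the harmonic Bergman space.

\begin{theorem}\label{thm:harmonic}
There are real-valued functions $f,g\in C_c^\infty(\D)$ such that
$$
T_fT_g=T_gT_f=0,\quad T_f\ne0,\quad T_g\ne0\quad\hbox{on }b^2(\D).
$$
\end{theorem}

The operators in Theorem \ref{thm:harmonic} are compact and self-adjoint, and their ranges are mutually orthogonal spaces of infinite dimension. Thus reality, smoothness and compact support together do not restore the Brown--Halmos conclusion.

Both operators are built from rows of moments that must be made orthogonal to each other. The construction can impose this orthogonality for a whole finite-dimensional family of kernels at once, which gives our second result.

\begin{theorem}\label{thm:poly}
Let $p\ge2$ be an integer. There are real-valued functions $f,g\in C_c^\infty(\D)$ such that
$$
T_fT_g=T_gT_f=0,\quad T_f\ne0,\quad T_g\ne0
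$$
on each of the spaces $A_q^2(\D)$ and $b_q^2(\D)$ with $1\le q\le p$.
\end{theorem}

The basic symbol is a cutoff of $\exp(i\tau\operatorname{Im}z^N)$. Its Toeplitz form is extremely small on a subspace of codimension $N$, and the error can be reduced without increasing $N$. By applying differential operators to this symbol, we approximate a given symbol while preserving prescribed vectors in its kernel. We do this to $f$ and $g$ in turn. At each stage, the error left by one symbol is much smaller than the reciprocal of the cost of adapting it to the other.

Oscillatory integrals with harmonic phase are the tool of Bukhgeim's work on the planar inverse potential problem \cite{Bukhgeim}. The reduction of a holomorphic amplitude modulo the range of $\partial+\Phi'$, which leaves finitely many terms when $\Phi$ is a polynomial, is classical in the saddle point method, see Pham \cite{Pham}. Section \ref{sec:osc} proves the quantitative form of these ideas that we need.

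We use the following notation. We write $D_r=\{z:|z|<r\}$ and $\|h\|_r=\sup_{D_r}|h|$. The Taylor coefficients of a holomorphic function $h$ at $0$ are $h_n$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, applied to functions, refer to the Hardy space $H^2$ of $\D$, so $\|h\|^2=\sum|h_n|^2$. For real $L\ge0$, the polynomials in $z$ of degree at most $L$ form the space $\cP_L$, and $\pi_L$ is the orthogonal projection of $H^2$ onto $\cP_L$. For a smooth function $U$, put
$$
|U|_m=\max_{i+j\le m}\sup|\partial^i\dbar^{\,j}U|.
$$
If $h,k$ are holomorphic near the support of $\varphi\in C_c^\infty(\D)$, put
$$
B_\varphi(h,k)=\int\varphi h\overline k\dd A.
$$

\section{Oscillatory symbols}\label{sec:osc}

In this section $C$ denotes positive absolute constants. For $K>0$ and $Z\ge1$, we say that $U$ has \emph{type} $(K,Z)$ if
\begin{equation}\label{eq:type}
|U|_m\le KZ^m(m!)^2\quad(m=0,1,2,\ldots).
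\end{equation}
By the Leibniz rule, a product of functions of types $(K,Z)$ and $(K',Z')$ has type $(KK',Z+Z')$. Fix a function $\chi:\mathbb C\to[0,1]$ of type $(C,C)$ that equals $1$ on $D_{1/2}$ and vanishes outside $\D$. Such Gevrey cutoffs are constructed in \cite[Sections 1.3--1.4]{Hormander}.

Let $N\ge1$ be an integer, let $R\ge1$, and let $1/40\le s\le1/20$. Set
\begin{equation}\label{eq:omega}
c(z)=(z/s)^N,\quad
\omega_\pm=\chi(c)e^{\pm R(c-\overline c)}.
\end{equation}
These functions are supported in $\overline{D_s}$, and $\omega_-=\overline{\omega_+}$. For $0\le j<N$ define
\begin{equation}\label{eq:ell}
\ell_j^\pm(h)=\sum_{0\le b\le R}\left(\mp\frac{s^N}R\right)^b
\left(\frac{j+1}N\right)_b h_{j+bN},
\end{equation}
where $(x)_b=x(x+1)\cdots(x+b-1)$ and $(x)_0=1$. In this sum the last rising factorial is at most $b!\le R^b$. Cauchy's estimates therefore give
\begin{equation}\label{eq:ell-properties}
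|\ell_j^\pm(h)|\le5^N\|h\|_{1/5},\quad
\ell_j^\pm(z^i)=\delta_{ij}\quad(0\le i,j<N).
\end{equation}

\begin{lemma}\label{lem:osc}
The functions $\omega_\pm$ have type $(C,CNR)$. Fix a sign. Suppose that $h$ is bounded and holomorphic in $D_{1/5}$ and that $\ell_j^\pm(h)=0$ for $0\le j<N$. Then
\begin{equation}\label{eq:osc}
|B_{\omega_\pm}(h,k)|\le Ce^{-\sqrt R/C}\|h\|_{1/5}\|k\|_s
\end{equation}
for every $k$ holomorphic near $\overline{D_s}$.
\end{lemma}

\begin{proof}
The function $G(c)=\chi(c)e^{\pm R(c-\overline c)}$ has type $(C,CR)$. If $|z|\le s$ and $|t|\le s/(2N)$, then $|c(z+t)-c(z)|\le e^{1/2}-1<1$. Hence the coefficient of $t^i$ in any power of $c(z+t)-c(z)$ has modulus at most $(2N/s)^i$. Composing formal Taylor series, we obtain for $i+j=m$
$$
|\partial^i\dbar^{\,j}\omega_\pm|
\le m!\left(\frac{2N}s\right)^m\sum_{a+b\le m}\frac{|G|_{a+b}}{a!\,b!}
\le C(CNR)^m(m!)^2.
$$
This is the first assertion.

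We prove \eqref{eq:osc} for the plus sign. For the minus sign, replace $R$ by $-R$ in the algebraic identities below. Assume $\|h\|_{1/5}\le1$ and pass to the variable $\zeta=z/s$, so that $c=\zeta^N$. Then $h=\sum a_n\zeta^n$ with $|a_n|\le4^{-n}$. Let $h^*$ be the sum of the terms with $n=j+bN$, $0\le j<N$ and $0\le b\le R$. We have
\begin{equation}\label{eq:tail}
|h-h^*|\le2\cdot4^{-R}\quad(|\zeta|\le1).
\end{equation}

Put $\delta F=F'+RN\zeta^{N-1}F$. The identity
$$
\zeta^{n+N}=\delta\left(\frac{\zeta^{n+1}}{RN}\right)-\frac{n+1}{RN}\zeta^n
$$
and induction on $b\le R$ give
$$
\zeta^{j+bN}=(-R)^{-b}\left(\frac{j+1}N\right)_b\zeta^j+\delta F_{j,b}.
$$
Here $F_{j,b}$ is a polynomial of degree at most $j+bN$. All the factors $(n+1)/(RN)$ that occur are at most $1$, so the moduli of its coefficients have sum at most $b/(RN)\le1$. Multiply by $a_{j+bN}$ and add. By the hypothesis on $h$,
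$$
h^*=\sum_{j<N}s^j\ell_j^+(h)\zeta^j+\delta F=\delta F,
$$
where $F=\sum a_{j+bN}F_{j,b}$ satisfies $|F|\le\sum2^{-n}=2$ for $|\zeta|\le2$.

Write $E=e^{R(c-\overline c)}$. Since $\partial(EF)=E\,\delta F$ and $\partial\overline k=0$,
\begin{equation}\label{eq:parts}
\int\chi(c)Eh^*\overline k\dd A(\zeta)
=-\int c'EH\overline k\dd A(\zeta),\quad H=(\partial\chi)(c)F.
\end{equation}
The function $H$ is supported where $1/2\le|c|\le1$. There $c$ is a local coordinate, and $\mathcal L=(1/c')\partial$ is differentiation with respect to $c$. As a function of $c$, each branch of $F$ is bounded by $2$ on the disk of radius $1/4$ about any point of this annulus. Consequently $|\mathcal L^mH|\le C^{m+1}(m!)^2$.

Since $\mathcal LE=RE$, integrating by parts $m$ more times replaces $H$ in \eqref{eq:parts} by $(-R)^{-m}\mathcal L^mH$. Also $\int_\D|c'|\dd A\le2\pi$. Thus the modulus of \eqref{eq:parts} is at most $C(Cm^2/R)^m\|k\|_s$. Take $m=\lfloor\sqrt{R/(eC)}\rfloor$ and use \eqref{eq:tail} to obtain \eqref{eq:osc}.
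\end{proof}

\section{Proof of Theorem \ref{thm:harmonic}}\label{sec:main}

Fix an integer $d\ge1$. Theorem \ref{thm:harmonic} needs only $d=1$, while larger values will be used in Section \ref{sec:poly}. From now on, constants $C$ may depend on $d$ and on nothing else. We first construct differential operators with prescribed values on a finite-dimensional space. We then describe one correction of a symbol, and finally we iterate.

We say that $A=\sum_j\alpha_j\partial^j$ is an operator of \emph{size} $L\ge1$ if its order is at most $L$ and its coefficients are holomorphic and bounded by $e^L$ in $D_{1/5}$. Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
\|Ah\|_{1/5}\le e^{CL^2}\|h\|_{1/2},\quad
\|Ak\|_s\le e^{CL^2}Z^L\|k\|_{s+1/Z}
\end{equation}
for $Z\ge1$ and $s\le1/5$. Put
$$
A^tU=\sum_j(-\partial)^j(\alpha_jU),\quad
\overline A^{\,t}U=\sum_j(-\dbar)^j(\overline{\alpha_j}U).
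$$
Every operator of the first kind commutes with every operator of the second kind. For two operators $A,A'$ we write
$$
\sigma(A,A';U)=A^t\,\overline{A'}^{\,t}U.
$$
If $U\in C_c^\infty(D_{1/10})$, integration by parts gives
\begin{equation}\label{eq:transpose}
B_{\sigma(A,A';U)}(h,k)=B_U(Ah,A'k).
\end{equation}
If $A,A'$ have size $L$ and $U$ has type $(K,Z)$, then
\begin{equation}\label{eq:sigma-bound}
|\sigma(A,A';U)|_m\le Ke^{CL^2}Z^{2L}(CZ)^m(m!)^2.
\end{equation}
Indeed, a product $\alpha_i\overline{\alpha'_j}$ has type $(e^{2L},10)$ on $D_{1/10}$, and $(m+n)!\le2^{m+n}m!\,n!$. The estimate \eqref{eq:sigma-bound} is local in $D_{1/10}$, and it uses \eqref{eq:type} only for derivatives of order at most $m+2L$.

Let $\Lambda\ge1$. We call a subspace $V\subset H^2$ \emph{$\Lambda$-admissible} if
$$
\|h\|\le e^\Lambda\|\pi_\Lambda h\|\quad(h\in V).
$$
In that case $\dim V\le\Lambda+1$.

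\begin{lemma}\label{lem:dual}
Let $V$ be $\Lambda$-admissible and let $L\ge\Lambda$. Let $(v_a)$ be the list formed by an orthonormal basis of $V$ and the monomials $z^n$ with $\Lambda<n\le L$. There are operators $Q_a$ such that $Q_a$ and $\partial Q_a$ have size $CL$ and
$$
Q_av_b=\delta_{ab}\quad\hbox{identically in }D_{1/5}.
$$
\end{lemma}

\begin{proof}
Let $v_1,\ldots,v_\nu$ be the basis of $V$. Admissibility gives $p_a\in\cP_\Lambda$ with $\|p_a\|\le e^\Lambda$ and $\langle v_b,p_a\rangle=\delta_{ab}$ for $a,b\le\nu$. To the monomial $z^n$ assign the polynomial $z^n-\sum_{a\le\nu}\langle z^n,v_a\rangle p_a$. We obtain polynomials $p_a\in\cP_L$ of norm at most $e^{CL}$ that are biorthogonal to the whole list. The list has at most $L+1$ members, and
$$
|\langle h,p_a\rangle|\le e^{CL}\|h\|_{1/8}\quad(h\in H^2).
$$

For $z\in D_{1/4}$ and an integer $m$, define
$$
(\widetilde Q_ah)(z)=\sum_{j=0}^m\frac{h^{(j)}(z)}{j!}\langle(\cdot-z)^j,p_a\rangle.
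$$
The coefficients of $\widetilde Q_a$ are polynomials in $z$ bounded by $e^{CL}$ in $D_{1/4}$. Since $\|h\|_{3/4}\le2\|h\|$, we have $|h^{(j)}(z)|/j!\le2^{j+1}\|h\|$. The Taylor polynomial of $h$ of degree $m$ at $z$ therefore differs from $h$ on $D_{1/8}$ by at most $6(3/4)^m\|h\|$. Hence
$$
|(\widetilde Q_av_b)(z)-\delta_{ab}|\le6e^{CL}(3/4)^m.
$$
For a suitable $m\le CL$, the holomorphic matrix $M(z)=((\widetilde Q_av_b)(z))$ is within $1/2$ of the identity in operator norm throughout $D_{1/4}$. The operators $Q_a=\sum_b(M^{-1})_{ab}\widetilde Q_b$ have the required values. Their coefficients are bounded by $e^{CL}$ in $D_{1/4}$, which also bounds those of $\partial Q_a$ in $D_{1/5}$.
\end{proof}

The iteration will preserve the following condition. We say that $(\varphi,V,r)$ \emph{satisfies $H(X)$} if $V$ is $X^{1/20}$-admissible, $1/40\le r\le1/20-5/X$, the function $\varphi$ is real, has type $(e^X,X)$ and is supported in $\overline{D_r}$, and
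\begin{equation}\label{eq:H}
|B_\varphi(h,k)|\le\exp(-X^{1/5})\|h\|\,\|k\|_r
\end{equation}
for all $h\in V$ and all $k$ holomorphic near $\overline{D_r}$. In the next two statements, $X$ is assumed to exceed a constant depending only on $d$, and
$$
\Lambda=X^{1/20}.
$$
We first replace the approximate vanishing in \eqref{eq:H} by an exact one.

\begin{lemma}\label{lem:potentials}
Suppose that $(\varphi,V,r)$ satisfies $H(X)$, and let $\nu=\dim V$. There are operators $A_0,\ldots,A_\nu$ of size $C\Lambda$ that annihilate $V$, and functions $U_{ab}$ of type $(Ce^X,CX)$ supported in $\overline{D_{r+3/X}}$, such that
\begin{equation}\label{eq:potentials}
\Bigl|\varphi-\sum_{a,b=0}^\nu\sigma(A_a,A_b;U_{ab})\Bigr|_\Lambda\le\frac1{3X}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:dual} with $L=\Lambda$, and set
$$
A_0=I-\sum_{a=1}^\nu v_aQ_a,\quad A_a=-\partial Q_a\quad(1\le a\le\nu).
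$$
These operators have size $C\Lambda$ and annihilate $V$. Define $\Phi_{00}=\varphi$ and, for $a,b\ge1$,
\begin{align*}
\Phi_{a0}(\zeta)&=\frac1\pi\int\frac{\varphi(z)v_a(z)}{\overline\zeta-\overline z}\dd A(z),\quad
\Phi_{0a}=\overline{\Phi_{a0}},\\
\Phi_{ab}(\zeta)&=\frac1\pi\int\varphi(z)v_a(z)\overline{v_b(z)}\log|\zeta-z|^2\dd A(z).
\end{align*}
Then $\partial\Phi_{a0}=v_a\varphi$, $\dbar\Phi_{0b}=\overline{v_b}\varphi$ and $\partial\dbar\Phi_{ab}=v_a\overline{v_b}\varphi$. We have $A_a^t=Q_a^t\partial$ for $a\ge1$, and $A_0^t+\sum Q_a^tv_a=I$. The commutation of the two kinds of transposes now gives
\begin{equation}\label{eq:representation}
\sum_{a,b=0}^\nu\sigma(A_a,A_b;\Phi_{ab})
=\Bigl(A_0^t+\sum_{a\ge1}Q_a^tv_a\Bigr)
\Bigl(\overline{A_0}^{\,t}+\sum_{b\ge1}\overline{Q_b}^{\,t}\overline{v_b}\Bigr)\varphi=\varphi
\end{equation}
in $D_{1/5}$. Derivatives of the potentials may be placed on their densities, so each $\Phi_{ab}$ has type $(Ce^X,CX)$ on $\D$.

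Next let $r+1/X\le|\zeta|\le1$. The functions of $z$ given by
$$
k(z)=\frac1{\zeta-z},\quad u(z)=\log|\zeta|+\log(1-z/\zeta)
$$
are holomorphic near $\overline{D_r}$ and bounded there by $CX$. Since $\log|\zeta-z|^2=u+\overline u$ and $\varphi$ is real,
$$
\pi\Phi_{a0}(\zeta)=B_\varphi(v_a,k),\quad
\pi\Phi_{ab}(\zeta)=B_\varphi(v_a,uv_b)+\overline{B_\varphi(v_b,uv_a)}.
$$
By \eqref{eq:H}, all the potentials are bounded by $K=CX\exp(-X^{1/5})$ at such points $\zeta$. They are harmonic outside $\overline{D_r}$. Interior estimates show that they have type $(K,CX)$ on the annulus $r+2/X\le|\zeta|\le1/10$.

Let $\theta$ be the convolution of the indicator of $D_{r+5/(2X)}$ with the multiple of $\chi(2Xz)$ that has integral $1$. Then $\theta$ has type $(C,CX)$, equals $1$ on $D_{r+2/X}$, and is supported in $\overline{D_{r+3/X}}$. Put $U_{ab}=\theta\Phi_{ab}$. By \eqref{eq:representation}, the difference in \eqref{eq:potentials} vanishes on $D_{r+2/X}$. Elsewhere $\varphi=0$ and $U_{ab}$ has type $(CK,CX)$. Thus \eqref{eq:sigma-bound} bounds the left side of \eqref{eq:potentials} by $\exp(C\Lambda^2-X^{1/5})$. Since $\Lambda^2=X^{1/10}$, the lemma follows.
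\end{proof}

For integers $|i|\le d$ and $0\le t\le d$, define an operator $J_{i,t}$ on power series by
$$
J_{i,t}z^n=
\begin{cases}
n^tz^{n+i},&n+i\ge0,\\
0,&n+i<0,
\end{cases}
$$
with $0^0=1$. Let $\cA$ be the linear span of these operators. The formal adjoint of $J_{i,t}$ in $H^2$ sends $z^n$ to $(n-i)^tz^{n-i}$ if $n\ge i$ and to $0$ otherwise, so it belongs to $\cA$. For a space $Y$ of functions holomorphic in $D_2$, write $\cA Y$ for the span of all $Jy$ with $J\in\cA$ and $y\in Y$. For two such spaces we then have
\begin{equation}\label{eq:symmetry}
Y'\perp\cA Y\quad\Longleftrightarrow\quad Y\perp\cA Y'.
\end{equation}

The next proposition is the inductive step. Set $\kappa=2000$.

\begin{proposition}\label{prop:step}
Suppose that $(\varphi,V,r)$ satisfies $H(X)$. Put $X'=X^{\kappa^2}$ and $r'=r+5/X$. There are a real function $\psi$ and a finite-dimensional space $Y$ of functions holomorphic in $D_2$ with the following properties.
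\begin{enumerate}
\item[(a)] The function $\psi$ has type $(e^{X'},X')$, is supported in $\overline{D_{r'}}$, and satisfies $|\psi-\varphi|_\Lambda\le1/X$.
\item[(b)] We have $Y\perp V$, and $B_\psi(h,k)=0$ for $h\in V$ and $k\in H^2$.
\item[(c)] If $h\in H^2\ominus Y$ and $k$ is holomorphic near $\overline{D_{r'}}$, then
$$
|B_\psi(h,k)|\le\exp\bigl(-(X')^{1/5}\bigr)\|h\|\,\|k\|_{r'}.
$$
\item[(d)] The space $\cP_d+\cA Y$ is $X^{100}$-admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
Use \eqref{eq:omega} and \eqref{eq:ell} with
$$
N=\lceil X^{10}\rceil,\quad R=\sqrt{X'},\quad s=r+4/X,
$$
and write $\omega=\omega_+$. Note that $\log(NR)\le C\log X$.

\emph{Step 1: approximation by oscillatory symbols.}
Let $U$ be one of the functions $U_{ab}$ in Lemma \ref{lem:potentials}. Write $z=x+iy$ and expand $U$ in a Fourier series on $(-\pi,\pi)^2$. With $|n|=\max(|n_1|,|n_2|)$, put
$$
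U^*=\sum_{|n|\le N}\widehat U(n)e^{i(n_1x+n_2y)}.
$$
Integration by parts gives $|\widehat U(n)|\le Ce^X(CXm^2/|n|)^m$ for every $m$ and $n\ne0$. Optimizing in $m$, we get
$$
|\widehat U(n)|\le C\exp\bigl(X-\sqrt{|n|/(CX)}\bigr).
$$
For $|n|>N$ we have $X\le|n|^{1/10}$, and so $|n|^X|\widehat U(n)|\le\exp(-|n|^{9/20}/C)$. It follows that $|U-U^*|_X\le\exp(-X^4)$ on $\D$.

On $D_{s-1/(2X)}$ we have $|c|\le e^{-N/X}\le\exp(-X^9)$. There $\omega=e^{Rc}\,\overline{e^{-Rc}}$ and $|e^{\pm Rc}-1|\le2R\exp(-X^9)$. Cauchy's estimates give $|\omega-1|_X\le\exp(-X^8)$ on $\overline{D_{s-1/X}}$, which contains the support of $U$. The types of $U$ and $\omega$ give $|U|_X,|\omega|_X\le\exp(X^2)$. From the identity $U-\omega U^*=(1-\omega)U+\omega(U-U^*)$ we conclude that
$$
|U-\omega U^*|_X\le\exp(-X^3).
$$
Apply \eqref{eq:sigma-bound} to this difference with $Z=1$. Together with \eqref{eq:potentials}, this yields
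\begin{equation}\label{eq:first-approximation}
\Bigl|\varphi-\sum_{a,b}\sigma(A_a,A_b;\omega U_{ab}^*)\Bigr|_\Lambda\le\frac2{3X}.
\end{equation}

Each plane wave factors as $e^{i(n_1x+n_2y)}=e^{\xi z}\,\overline{e^{-\xi z}}$ with $\xi=(n_2+in_1)/2$. Hence the sum in \eqref{eq:first-approximation} equals
$$
\sum_{\mu=1}^S\sigma(A_\mu^+,A_\mu^-;\omega),
$$
where $\mu$ enumerates the triples $(a,b,n)$ and
$$
A_\mu^+=\widehat U_{ab}(n)e^{\xi z}A_a,\quad A_\mu^-=e^{-\xi z}A_b.
$$
We have $S\le X^{21}$. All the operators $A_\mu^\pm$ have size $CX^{10}$ and annihilate $V$.

\emph{Step 2: a perturbation that ensures admissibility.}
Let $\mathcal I$ be the set of triples $\iota=(\mu,\pm,j)$ with $1\le\mu\le S$ and $0\le j<N$. It has at most $CX^{31}$ elements. Put $L=X^{32}$. Choose integers
$$
n(\iota,t)\in(\Lambda+2d,\,L-2d]\quad(\iota\in\mathcal I,\ 0\le t\le d)
$$
whose mutual distances exceed $2d$. Lemma \ref{lem:dual} gives operators $E_n$ of size $CL$, for $\Lambda<n\le L$, that annihilate $V$ and satisfy $E_nz^{n'}=\delta_{nn'}$ for $\Lambda<n'\le L$. For $|\tau|\le1$, define
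$$
A_\mu^\pm(\tau)=A_\mu^\pm+\overline\tau\sum_{j<N}\sum_{t=0}^dz^jE_{n((\mu,\pm,j),t)}.
$$
These operators have size $CL$ and annihilate $V$. For $\iota=(\mu,\pm,j)$, define $y_\iota(\tau)\in H^2$ by
\begin{equation}\label{eq:y}
\langle h,y_\iota(\tau)\rangle=\ell_j^\pm\bigl(A_\mu^\pm(\tau)h\bigr)\quad(h\in H^2).
\end{equation}
By \eqref{eq:ell-properties} and \eqref{eq:cauchy}, the $n$th Taylor coefficient of $y_\iota(\tau)$ has modulus at most $2^{-n}\exp(CX^{64})$. Thus $y_\iota(\tau)$ is holomorphic in $D_2$ and
\begin{equation}\label{eq:y-bound}
\|J_{i,t}y_\iota(\tau)\|\le\exp(CX^{64}).
\end{equation}
Moreover, $y_\iota(\tau)=y_\iota(0)+\tau\widetilde y_\iota$. By the second formula in \eqref{eq:ell-properties}, the coefficient of $z^n$ in $\widetilde y_\iota$, for $\Lambda<n\le L$, is $1$ if $n$ is one of $n(\iota,0),\ldots,n(\iota,d)$, and is $0$ otherwise.

Form the square matrix $G(\tau)$ whose entry in row $(\iota',i',t')$ and column $(\iota,i,t)$ is the coefficient of $z^{n(\iota',t')+i'}$ in $J_{i,t}y_\iota(\tau)$. Here $|i|,|i'|\le d$ and $0\le t,t'\le d$. Its order $M$ is at most $X^{32}$. We have $G(\tau)=G(0)+\tau\widetilde G$, and the spacing of the integers $n(\iota,t)$ shows that the entries of $\widetilde G$ are
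$$
\delta_{\iota\iota'}\,\delta_{ii'}\,n(\iota,t')^t.
$$
So $\widetilde G$ is a direct sum of Vandermonde matrices, and $\det\widetilde G$ is a nonzero integer. This integer is the leading coefficient of the polynomial $\det G(\tau)$. Cauchy's inequality provides a number $\tau$ with
$$
|\tau|=\exp(-X^{65}),\quad|\det G(\tau)|\ge|\tau|^M\ge\exp(-X^{97}).
$$
Fix this $\tau$. By \eqref{eq:y-bound} and Cramer's rule, the inverse of $G(\tau)$ has operator norm at most $\exp(X^{98})$.

Let $Y$ be the span of the functions $y_\iota(\tau)$. Take
$$
h=p+\sum x_{\iota,i,t}J_{i,t}y_\iota(\tau),\quad p\in\cP_d.
$$
The degrees that index the rows of $G(\tau)$ lie in $(d,L]$. Hence $G(\tau)x$ is a list of distinct Taylor coefficients of $\pi_Lh$, and the Euclidean norm of $x$ is at most $\exp(X^{98})\|\pi_Lh\|$. By \eqref{eq:y-bound}, $\|h-p\|\le\exp(X^{99})\|\pi_Lh\|$. Also $\|p\|\le\|\pi_Lh\|+\|h-p\|$. These estimates prove (d).

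\emph{Step 3: the new symbol.}
Define
$$
\psi_0=\sum_{\mu=1}^S\sigma\bigl(A_\mu^+(\tau),A_\mu^-(\tau);\omega\bigr),\quad
\psi=\operatorname{Re}\psi_0.
$$
By Lemma \ref{lem:osc} and \eqref{eq:sigma-bound}, $\psi$ has type $(\exp(CX^{64}),CNR)$, and therefore type $(e^{X'},X')$. The same estimate shows that the perturbation in Step 2 changes the sum in \eqref{eq:first-approximation} by at most $|\tau|\exp(CX^{64})\le1/(3X)$ in the norm $|\cdot|_\Lambda$. Since $\varphi$ is real, (a) follows.

By \eqref{eq:transpose},
\begin{equation}\label{eq:form-psi}
2B_\psi(h,k)=\sum_{\mu=1}^S\sum_\pm
B_{\omega_\pm}\bigl(A_\mu^\pm(\tau)h,A_\mu^\mp(\tau)k\bigr).
\end{equation}
All the operators $A_\mu^\pm(\tau)$ annihilate $V$, so \eqref{eq:y} and \eqref{eq:form-psi} give (b). If $h\perp Y$, then \eqref{eq:y} allows us to apply Lemma \ref{lem:osc} to every term in \eqref{eq:form-psi}. Using \eqref{eq:cauchy} with $Z=X$, we find
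$$
|B_\psi(h,k)|\le\exp\bigl(CX^{64}-(X')^{1/4}/C\bigr)\|h\|\,\|k\|_{r'}.
$$
This implies (c).
\end{proof}

We now apply Proposition \ref{prop:step} to two symbols in turn.

\begin{proposition}\label{prop:pair}
There are nonzero real functions $f,g\in C_c^\infty(D_{1/10})$ such that, for all $h,k\in H^2$,
\begin{equation}\label{eq:moments}
\int f(z)z^i\overline{k(z)}\dd A(z)=\int g(z)z^i\overline{k(z)}\dd A(z)=0\quad(0\le i\le d)
\end{equation}
and
\begin{equation}\label{eq:double}
\iint f(z)g(w)\frac{z^i\overline w^{\,l}}{(1-z\overline w)^m}\overline{k(z)}h(w)\dd A(w)\dd A(z)=0
\end{equation}
whenever $0\le i,l\le d$ and $1\le m\le d+1$.
\end{proposition}

\begin{proof}
Take $X_0$ large, and put
$$
X_j=X_0^{\kappa^j},\quad\Lambda_j=X_j^{1/20},\quad
r_j=\frac1{40}+\sum_{i<j}\frac5{X_i}.
$$
Then $\Lambda_{j+1}=X_j^{100}$. We may assume $\sum_j5/X_j<1/40$.

We first explain how to start a symbol. Let $j\in\{0,1\}$, and suppose that a $\Lambda_j$-admissible space $V_j$ is given. Put $n=\lfloor\Lambda_j\rfloor+1$. Lemma \ref{lem:dual} gives an operator $E$ of size $C\Lambda_j$ that annihilates $V_j$ and satisfies $Ez^n=1$. Let $\theta_0$ be the multiple of $\chi(40z)$ with integral $1$, and set
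$$
\varphi_j=\sigma(E,E;\theta_0).
$$
This function is real, and it has type $(e^{X_j},X_j)$ by \eqref{eq:sigma-bound}. By \eqref{eq:transpose}, $B_{\varphi_j}(h,k)=0$ for $h\in V_j$. So $(\varphi_j,V_j,r_j)$ satisfies $H(X_j)$. Also $B_{\varphi_j}(z^n,z^n)=1$, which implies
\begin{equation}\label{eq:seed}
\sup|\varphi_j|\ge1\quad(j=0,1).
\end{equation}

Begin with $V_0=\cP_d$. Whenever $(\varphi_j,V_j,r_j)$ satisfies $H(X_j)$, let $\varphi_{j+2}$ and $Y_j$ be the function and the space supplied by Proposition \ref{prop:step}, and put
$$
V_{j+1}=\cP_d+\cA Y_j.
$$
This space is $\Lambda_{j+1}$-admissible by (d). The preceding paragraph supplies $\varphi_0$, and supplies $\varphi_1$ once $V_1$ is known.

Suppose that steps $j$ and $j+1$ have been made. By (b), $Y_{j+1}\perp\cA Y_j$, so \eqref{eq:symmetry} gives $Y_j\perp\cA Y_{j+1}$. Also $Y_j\perp V_j\supset\cP_d$. Therefore
$$
V_{j+2}\perp Y_j.
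$$
Properties (a) and (c) from step $j$ now show that $(\varphi_{j+2},V_{j+2},r_{j+2})$ satisfies $H(X_{j+2})$. Thus the construction continues indefinitely.

By (a), $|\varphi_{j+2}-\varphi_j|_{\Lambda_j}\le1/X_j$. Hence the limits
$$
f=\lim_{j\to\infty}\varphi_{2j},\quad g=\lim_{j\to\infty}\varphi_{2j+1}
$$
exist in $C^\infty$. They are real and supported in $\overline{D_{1/20}}$. They are nonzero by \eqref{eq:seed}, since $\sum1/X_j<1$. Every $V_j$ contains $\cP_d$, so (b) gives \eqref{eq:moments}.

For a real symbol $\varphi$ supported in $\overline{D_{1/20}}$, let $S_\varphi$ be the bounded self-adjoint operator on $H^2$ with $\langle S_\varphi h,k\rangle=B_\varphi(h,k)$. Let $\Pi_j$ be the orthogonal projection onto $Y_j$. By (c), $S_{\varphi_{j+2}}(I-\Pi_j)$ tends to $0$ in operator norm, and so does its adjoint. Consequently, as $j\to\infty$ through odd values,
$$
u_j=\Pi_jS_{\varphi_{j+2}}h\longrightarrow S_gh\quad\hbox{in }H^2.
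$$
Let $J\in\cA$. Then $Ju_j\to JS_gh$ uniformly on $D_{1/10}$. Since $Ju_j\in V_{j+1}$, property (b) from step $j+1$ gives $B_{\varphi_{j+3}}(Ju_j,k)=0$. Passing to the limit, we obtain
\begin{equation}\label{eq:limit}
B_f(JS_gh,k)=0\quad(J\in\cA,\ h,k\in H^2).
\end{equation}

Finally, the Taylor coefficients of $y=S_gh$ are $y_n=\int gh\overline w^{\,n}\dd A$. They vanish for $n\le d$, by the conjugate of \eqref{eq:moments}. Expanding the kernel gives
$$
\int g(w)h(w)\frac{z^i\overline w^{\,l}}{(1-z\overline w)^m}\dd A(w)
=\sum_{n>d}\binom{n-l+m-1}{m-1}y_nz^{n+i-l}.
$$
The binomial coefficient is a polynomial in $n$ of degree $m-1\le d$, and $|i-l|\le d$. So the right side is $Jy$ for some $J\in\cA$, and \eqref{eq:double} follows from \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harmonic}]
Take $f,g$ from Proposition \ref{prop:pair} with $d=1$, and let $h$ be a holomorphic polynomial. By \eqref{eq:moments}, both symbols integrate to zero against every function in $H^2$. Hence the last two terms in \eqref{eq:harmonic} contribute nothing, and
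$$
(T_gh)(z)=\frac1\pi\int\frac{g(w)h(w)}{(1-z\overline w)^2}\dd A(w).
$$
This function is holomorphic near $\overline\D$, so the same simplification applies when $T_f$ acts on it. For $x\in\D$ we obtain
$$
(T_fT_gh)(x)=\frac1{\pi^2}\iint
\frac{f(z)g(w)h(w)}{(1-x\overline z)^2(1-z\overline w)^2}\dd A(w)\dd A(z)=0,
$$
by \eqref{eq:double} with $i=l=0$, $m=2$ and $k(z)=(1-\overline xz)^{-2}$. Since the symbols are real, $T_f$ and $T_g$ commute with complex conjugation. Thus $T_fT_g$ vanishes on all harmonic polynomials, which are dense in $b^2(\D)$. Taking adjoints gives $T_gT_f=0$.

If $T_f=0$, then $\int fz^a\overline z^b\dd A=0$ for all $a,b\ge0$, and the Weierstrass theorem gives $f=0$. Therefore $T_f\ne0$, and likewise $T_g\ne0$.
\end{proof}

\section{Proof of Theorem \ref{thm:poly}}\label{sec:poly}

Let $P_q$ be the orthogonal projection of $L^2(\D,dA)$ onto $A_q^2(\D)$, and let $\overline P_q$ be the projection onto the conjugate space. Koshelev \cite{Koshelev} showed that $P_q$ has the kernel
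\begin{equation}\label{eq:koshelev}
\frac q{\pi(1-z\overline w)^{2q}}\sum_{j=0}^{q-1}(-1)^j\binom q{j+1}\binom{q+j}q
|1-z\overline w|^{2(q-1-j)}|z-w|^{2j},
\end{equation}
see also \cite{Balk}. We use only the fact that the sum is a polynomial of degree at most $q-1$ in each of $z,\overline z,w,\overline w$.

Every function in $A_q^2(\D)$ has the form $\sum_{j<q}\overline z^jh_j$ with holomorphic $h_j$. By Almansi's decomposition \cite{ACL}, every function in $b_q^2(\D)$ has the form $\sum_{j<q}|z|^{2j}u_j$ with harmonic $u_j$. Dilation and Taylor expansion then show that the monomials $z^a\overline z^b$ with $b<q$ span a dense subspace of $A_q^2(\D)$, and that those with $\min(a,b)<q$ span a dense subspace of $b_q^2(\D)$.

\begin{lemma}\label{lem:projection}
The projections $P_q$ and $\overline P_q$ commute, and the orthogonal projection onto $b_q^2(\D)$ is $P_q+\overline P_q-P_q\overline P_q$.
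\end{lemma}

\begin{proof}
Monomials $z^a\overline z^b$ with different values of $a-b$ are orthogonal. When $a-b$ is fixed, one of the conditions $a<q$ and $b<q$ implies the other. So, in each angular frequency, the range of one projection contains the range of the other. This proves that they commute. The stated operator is then the projection onto the closed sum of their ranges, which is $b_q^2(\D)$.
\end{proof}

Write $M_\varphi$ for multiplication by $\varphi$ on $L^2(\D,dA)$.

\begin{proposition}\label{prop:blocks}
Let $f,g$ be given by Proposition \ref{prop:pair} with $d=2p$, and let $1\le q\le p$. Then
\begin{equation}\label{eq:offdiagonal}
P_qM_\varphi\overline P_q=\overline P_qM_\varphi P_q=0\quad(\varphi\in\{f,g\})
\end{equation}
and
\begin{equation}\label{eq:diagonal}
P_qM_fP_qM_gP_q=\overline P_qM_f\overline P_qM_g\overline P_q=0.
\end{equation}
\end{proposition}

\begin{proof}
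Let $h,k$ be holomorphic polynomials, and let $0\le a,b<q$. The $L^2$ inner product of $\varphi z^b\overline h$ with $\overline z^ak$ is
$$
\int\varphi z^{a+b}\overline{hk}\dd A,
$$
which vanishes by \eqref{eq:moments}. By density, $P_qM_\varphi\overline P_q=0$. Taking adjoints completes the proof of \eqref{eq:offdiagonal}.

Next use \eqref{eq:koshelev} to write the $L^2$ inner product of $M_fP_qM_g(\overline z^bh)$ with $\overline z^ak$ as a double integral. Expand the polynomial in \eqref{eq:koshelev}, absorb the powers of $w$ into $h(w)$, and absorb the powers of $\overline z$ into $\overline{k(z)}$. The result is a finite linear combination of the integrals in \eqref{eq:double}, with $m=2q$ and $i,l\le2q-2$. All of them vanish. This proves the first identity in \eqref{eq:diagonal}. The second follows by conjugation, since $f$ and $g$ are real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
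Take $f,g$ as in Proposition \ref{prop:blocks}. The first identity in \eqref{eq:diagonal} says that $T_fT_g=0$ on $A_q^2(\D)$.

Let $P$ be the projection onto $b_q^2(\D)$, and let $\varphi\in\{f,g\}$. The range of $P_q\overline P_q$ lies in the ranges of both $P_q$ and $\overline P_q$. Hence \eqref{eq:offdiagonal} and Lemma \ref{lem:projection} give $PM_\varphi P_q\overline P_q=0$. Using this identity, its adjoint, and \eqref{eq:offdiagonal} again, we obtain
$$
PM_\varphi P=P_qM_\varphi P_q+\overline P_qM_\varphi\overline P_q.
$$
Multiply these expressions for $f$ and $g$. The two mixed products vanish because $P_q$ and $\overline P_q$ commute and \eqref{eq:offdiagonal} holds. The other two vanish by \eqref{eq:diagonal}. Thus $T_fT_g=0$ on $b_q^2(\D)$.

On each space, taking adjoints gives $T_gT_f=0$. Each space contains the holomorphic polynomials, so both operators are nonzero, as in the proof of Theorem \ref{thm:harmonic}.
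\end{proof}

\section{Concluding remarks}

Our proofs depend on two features of the disk. Harmonic functions split into holomorphic and antiholomorphic parts, which makes Lemma \ref{lem:osc} available. Also, the reproducing kernels are explicit, which leads to the Vandermonde determinants in Proposition \ref{prop:step}. We have not treated general planar domains. In higher real dimensions the first feature is absent, and we do not know the answer to the following question.

\begin{question}
Let $n\ge3$, and let $f,g$ be bounded functions on the unit ball of $\mathbb R^n$. If $T_fT_g=0$ on the harmonic Bergman space of this ball, must $f$ or $g$ vanish almost everywhere?
\end{question}

The iteration also needs two different symbols, since the accuracy reached for one of them pays for the next correction. It does not decide whether a nonzero Toeplitz operator on $b^2(\D)$ can have square zero.

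\begin{thebibliography}{99}

\bibitem{AC}
P. Ahern and \v Z. \v Cu\v ckovi\'c,
\emph{A theorem of Brown--Halmos type for Bergman space Toeplitz operators},
J. Funct. Anal. \textbf{187} (2001), 200--210.

\bibitem{AV}
A. Aleman and D. Vukoti\'c,
\emph{Zero products of Toeplitz operators},
Duke Math. J. \textbf{148} (2009), 373--403.

\bibitem{AR}
A. Alexandrov and G. Rozenblum,
\emph{Finite rank Toeplitz operators: some extensions of D. Luecking's theorem},
J. Funct. Anal. \textbf{256} (2009), 2291--2303.

\bibitem{ACL}
N. Aronszajn, T. M. Creese and L. J. Lipkin,
\emph{Polyharmonic Functions},
Clarendon Press, Oxford, 1983.

\bibitem{ABR}
S. Axler, P. Bourdon and W. Ramey,
\emph{Harmonic Function Theory},
Second Edition, Graduate Texts in Mathematics, vol. 137, Springer, New York, 2001.

\bibitem{Balk}
M. B. Balk,
\emph{Polyanalytic Functions},
Akademie Verlag, Berlin, 1991.

\bibitem{BH}
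A. Brown and P. R. Halmos,
\emph{Algebraic properties of Toeplitz operators},
J. Reine Angew. Math. \textbf{213} (1964), 89--102.

\bibitem{Bukhgeim}
A. L. Bukhgeim,
\emph{Recovering a potential from Cauchy data in the two-dimensional case},
J. Inverse Ill-Posed Probl. \textbf{16} (2008), 19--33.

\bibitem{CL}
B. R. Choe and Y. J. Lee,
\emph{Commuting Toeplitz operators on the harmonic Bergman space},
Michigan Math. J. \textbf{46} (1999), 163--174.

\bibitem{CuLe}
\v Z. \v Cu\v ckovi\'c and T. Le,
\emph{Toeplitz operators on Bergman spaces of polyanalytic functions},
Bull. Lond. Math. Soc. \textbf{44} (2012), 961--973.

\bibitem{DZ}
X.-T. Dong and Z.-H. Zhou,
\emph{Products of Toeplitz operators on the harmonic Bergman space},
Proc. Amer. Math. Soc. \textbf{138} (2010), 1765--1773.

\bibitem{GZ}
K. Guo and D. Zheng,
\emph{Toeplitz algebra and Hankel algebra on the harmonic Bergman space},
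J. Math. Anal. Appl. \textbf{276} (2002), 213--230.

\bibitem{Hormander}
L. H\"ormander,
\emph{The Analysis of Linear Partial Differential Operators I},
Second Edition, Springer, Berlin, 1990.

\bibitem{Koshelev}
A. D. Koshelev,
\emph{On the kernel function of the Hilbert space of functions polyanalytic in a disc},
Dokl. Akad. Nauk SSSR \textbf{232} (1977), 277--279.

\bibitem{Luecking}
D. H. Luecking,
\emph{Finite rank Toeplitz operators on the Bergman space},
Proc. Amer. Math. Soc. \textbf{136} (2008), 1717--1723.

\bibitem{Pham}
F. Pham,
\emph{Vanishing homologies and the $n$ variable saddlepoint method},
in Singularities, Part 2, Proc. Sympos. Pure Math., vol. 40,
Amer. Math. Soc., Providence, RI, 1983, 319--333.

\bibitem{WZ}
J. Wang and X. Zhao,
\emph{Zero products of Toeplitz operators with harmonic symbols on the Bergman space of the unit ball},
preprint, 2026, arXiv:2610.26139.

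\end{thebibliography}
\end{document}
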